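\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Teo}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rH}{{\rm H}}
\newcommand{\rT}{{\rm T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Differentiability of Mather's average action without integrability in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox[c]{4.5in}{\small We prove that every torus of dimension at least $18$ carries a smooth Riemannian metric which has the same $\beta$-function as the standard flat metric, but whose geodesic flow has no invariant Lagrangian graph other than the zero section. In class $C^2$, dimension $6$ is enough. Thus differentiability of $\beta$ does not imply integrability, and the stable norm does not detect flatness.}
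\end{center}

\section{Introduction}\label{sec1}

Mather's $\beta$-function of a Tonelli Lagrangian on a closed manifold $M$ assigns to each class in $\rH_1(M;\R)$ the least average action of an invariant measure with that rotation vector. If the system is $C^0$-{\it integrable}, that is, if $\rT^*M$ is foliated by invariant Lipschitz Lagrangian graphs, one in each cohomology class, then $\beta$ is $C^1$. Massart and Sorrentino \cite{MS} proved the converse on $\T^2$. They also showed that $\beta$ is never $C^1$ on a surface other than the sphere, the projective plane, the Klein bottle and the torus, and they asked whether regularity of $\beta$ forces integrability in general. The essential case is that of $\T^n$ with $n\geq3$; see also \cite[Question 1.7]{Motonaga}.

For a geodesic flow, $\beta$ is half the square of the stable norm, and the known results point towards rigidity. A metric on $\T^2$ with differentiable stable norm is flat (Bangert \cite{Bangert94}). A metric on $\T^n$ with the same stable norm as a flat metric $g_0$ is flat if it has the same volume as $g_0$ (Burago and Ivanov \cite{BI}), or if $n\geq3$ and it is close to $g_0$ in the smooth topology (Marques, Neves and Sun \cite[Theorem 1.1]{MNS}). The latter authors leave open whether closeness can be dropped. The non-rigidity results of \cite{MNS,Nguyen} concern a different object, the stable norm on $\rH_{n-1}$.

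In this article we answer the question of \cite{MS}, and that of \cite{MNS} for $\rH_1$, in the negative. Call a Euclidean norm on $\rH_1(M;\R)$ {\it rational} if its square takes rational values on integer classes.

\medskip
\noindent{\bf Main Results.} {\it Let $M$ be a closed connected manifold of dimension $n$, and let $\|\cdot\|$ be a Euclidean norm on $\rH_1(M;\R)$.
\begin{itemize}
\item[{\rm(i)}] If $n\geq18$ and $\|\cdot\|$ is rational, there is a $C^\infty$ Riemannian metric on $M$ with $\beta(h)=\frac12\|h\|^2$ for all $h$ {\rm[Theorem \ref{main}(a)]}.
\item[{\rm(ii)}] If $r\geq2$ is an integer and $n\geq r+4$, there is such a metric of class $C^r$, whether or not $\|\cdot\|$ is rational {\rm[Theorem \ref{main}(b)]}.
\item[{\rm(iii)}] In both cases the metric can be chosen so that the zero section is the only invariant Lipschitz Lagrangian graph {\rm[Theorem \ref{main}]}.
\end{itemize}}

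In particular, for Tonelli Lagrangians in the usual $C^2$ sense, the theorem of \cite{MS} on $\T^2$ fails on $\T^n$ for every $n\geq6$, and in these dimensions the topology of $M$ puts no obstruction on the smoothness of $\beta$. We do not settle the dimensions $3$, $4$ and $5$; see Remark \ref{open}.

We confine minimizing geodesics to thin tubes, following Hedlund \cite{Hedlund}. That method is known to produce polytopes as unit balls of the stable norm \cite{Bangert90,BB,Jotz}. To obtain an ellipsoid we let the tubes branch. At each turn a geodesic chooses which handles to run through, and the price of the choice is set by an adding machine so that the optimal average price is quadratic. The difficulty is that a geodesic may cheat, by drifting sideways and thereby resetting the machine.

For (ii), cheating is prevented by a function which is flat on a Cantor set and maps it onto an interval, as in Whitney's example \cite{Whitney}. Finitely differentiable examples in high dimension were used for other purposes in Aubry--Mather theory in \cite{BIK,Mather04}, and the link between dimension and smoothness for adding machines goes back to \cite{GT}. Sard's theorem forbids such a function in class $C^\infty$. For (i) we store the digits of the machine on the disks of a Tower of Hanoi, whose pegs are encoded by piecewise affine maps in the manner of Moore \cite{Moore}.

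Section \ref{sec2} fixes the notation. Section \ref{sec3} reduces the problem to a discrete one, which is solved in finite differentiability in Section \ref{sec4} and in the smooth case in Section \ref{sec5}. The main results are deduced in Section \ref{sec6}.

\section{Mather's average action and the stable norm}\label{sec2}

Let $M$ be a closed connected manifold and $g$ a Riemannian metric of class at least $C^2$. Then $L(x,v)=\frac12g_x(v,v)$ is a Tonelli Lagrangian, and $\beta(h)$ is the minimum of $\int L\,d\mu$ over the invariant probability measures with rotation vector $h$ \cite{Mather91}. The {\it stable norm} is the norm on $\rH_1(M;\R)$ given on integer classes by
$$\|h\|_g=\lim_{j\to\infty}\frac1j\inf\{\len_g(\gamma):\ \gamma\text{ a closed curve of class }jh\}.$$
It is a standard fact that $\beta(h)=\frac12\|h\|_g^2$; see \cite{Bangert99,Massart97}. Every closed curve satisfies $\len_g(\gamma)\geq\|[\gamma]\|_g$. Hence a norm $\|\cdot\|$ equals $\|\cdot\|_g$ as soon as the following two conditions hold:
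\begin{itemize}
\item[(S1)] there is $C$ such that $\len_g(\gamma)\geq\|[\gamma]\|-C$ for every closed curve $\gamma$;
\item[(S2)] every ray of $\rH_1(M;\R)$ contains a class $h\neq0$ for which there are closed curves $\gamma_T$ with $[\gamma_T]/T\to h$ and $\len_g(\gamma_T)/T\to\|h\|$.
\end{itemize}

We shall present Euclidean norms as quotients of diagonal ones. Coordinates in $\R^d$ are written as superscripts.

\begin{Lem}\label{quotient}
Let $\|\cdot\|$ be a Euclidean norm on $\rH_1(M;\R)$. There are weights $w_1,\dots,w_d>0$ and classes $h_1,\dots,h_d\in2\rH_1(M;\Z)$ such that
\begin{equation}\label{quot}
\|h\|=\min\{|v|:\Lambda v=h\},\quad\text{where }\ |v|^2=\sum_iw_i(v^i)^2,\quad\Lambda v=\sum_iv^ih_i .
\end{equation}
If $\|\cdot\|$ is rational, the weights can be taken equal.
\end{Lem}

\begin{proof}
By duality, \eqref{quot} means that $\|c\|_*^2=\sum_iw_i^{-1}\langle c,h_i\rangle^2$ on $\rH^1(M;\R)$. The forms $\langle\cdot,h\rangle^2$ with $h\in2\rH_1(M;\Z)$ generate a convex cone which is dense in the cone of nonnegative forms, so it contains all positive definite ones. If $\|\cdot\|$ is rational, diagonalize $\|\cdot\|_*^2$ over $\Q$, write each coefficient as a sum of four rational squares, and clear denominators. If $\rH_1(M;\R)=0$, take $d=1$ and $h_1=0$.
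\end{proof}

From now on $|\cdot|$ is this norm when applied to vectors of $\R^d$, and $y\cdot e$ is the associated scalar product.

\section{From machines to metrics}\label{sec3}

A {\it box} is a product of nondegenerate compact intervals. Maps on a box are understood to extend to a neighbourhood with the same regularity.

\begin{Def}
Let $2\leq r\leq\infty$. A $C^r$ {\rm machine} of dimension $m$ is a finite directed graph, with loops and multiple edges allowed, in which each edge $\sigma$ carries
\begin{itemize}
\item a box $D_\sigma\subset\R^m$ and an orientation-preserving $C^{r+1}$ embedding $A_\sigma:D_\sigma\to\R^m$;
\item a vector $e_\sigma\in\{0,1\}^d$ and a $C^r$ function $\kappa_\sigma:D_\sigma\to\R$.
\end{itemize}
A {\rm pseudo-orbit} is a sequence $(\sigma_t,z_t)$, where the $\sigma_t$ form a path in the graph and $z_t\in D_{\sigma_t}$. Its {\rm jumps} are $\e_t=|z_{t+1}-A_{\sigma_t}z_t|_\infty$, and its {\rm energy} is $E=\sum_t\e_t^2$. It is an {\rm orbit} if all its jumps vanish.
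\end{Def}

\begin{Def}
A machine is {\rm quadratic} if it has the following two properties.
\begin{itemize}
\item[{\rm(Q1)}] There is $C$ such that, for every $y\in\R^d$ and every finite pseudo-orbit,
$$\sum_t\big(\kappa_{\sigma_t}(z_t)-2y\cdot e_{\sigma_t}+|y|^2\big)\geq-C(1+E).$$
\item[{\rm(Q2)}] For every $y\in[0,1)^d$ there is an infinite orbit along which the averages of $e_{\sigma_t}$ and of $\kappa_{\sigma_t}(z_t)$ converge to $y$ and to $|y|^2$. The distance from $z_t$ to $\partial D_{\sigma_t}$ has a positive lower bound independent of $t$ and $y$.
\end{itemize}
\end{Def}

\begin{Prop}\label{realization}
Assume that
\begin{itemize}
\item $\|\cdot\|$ is a norm on $\rH_1(M;\R)$ written as in \eqref{quot};
\item there is a $C^r$ machine of dimension $m$ which is quadratic for $|\cdot|$;
\item $n=\dim M\geq m+3$.
\end{itemize}
Then there are a $C^r$ metric $g$ on $M$ and a compact set $\cK\neq M$ such that every metric $g'\geq g$ which coincides with $g$ on $\cK$ has stable norm $\|\cdot\|$.
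\end{Prop}

\begin{proof}
{\bf Step 1: making the boxes disjoint.} Choose disjoint compact intervals $J_\sigma\subset(0,1)$, one for each edge, and disjoint compact intervals $Y_u$, one for each vertex. For the edges $\sigma:u\to u'$, choose disjoint compact intervals $Y'_\sigma\subset\operatorname{int}Y_{u'}$. Replace $D_\sigma$ by
$$J_\sigma\times Y_u\times D_\sigma\times[0,1]^{n-m-3}\subset\R^{n-1}.$$
Extend $A_\sigma$ by the increasing affine bijections $J_\sigma\to[0,1]$ and $Y_u\to Y'_\sigma$, and by the identity on the last factor.

Now the $D_\sigma$ are pairwise disjoint, and so are the $A_\sigma(D_\sigma)$. If two consecutive edges do not form a path, the jump between them is bounded below. Cutting at such places shows that (Q1) holds, with a new constant $C$, for {\it arbitrary} sequences of edges. Every infinite orbit lifts, its first coordinate being determined by nested intervals, and (Q2) persists.

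\medskip
{\bf Step 2: the model.} Put $\Delta=|(1,\dots,1)|$. For $R>0$ let $\cP$ be the finite set of $P\in\Z^d$ with $\big||P|-R\big|\leq\Delta$. For $P\in\cP$ put
$$\ell_\sigma(z)=\frac{R^2+|P|^2+2P\cdot e_\sigma+\kappa_\sigma(z)}{2R}.$$
Uniformly, $\ell_\sigma=R+O(1)$ as $R\to\infty$. Fix $R$ so large that $2R\geq C$ and $\Delta+3\leq\ell_\sigma\leq2R$. For a unit vector $c\in\R^d$ and $y=Rc-P$, we have
\begin{equation}\label{square}
\ell_\sigma(z)-c\cdot(P+e_\sigma)=\frac{\kappa_\sigma(z)-2y\cdot e_\sigma+|y|^2}{2R}.
\end{equation}

Let $Q\subset\R^{n-1}$ be a cube whose interior contains all the $D_\sigma$ and $A_\sigma(D_\sigma)$. Let $N_P$ be the union of the {\it base} $Q\times[0,1]$ and the {\it handles} $D_\sigma\times[1,2]$, where the point $(z,2)$ of handle $\sigma$ is glued to $(A_\sigma z,0)$. In the coordinates $(z,\tau)$, give $N_P$ the $C^r$ metric
$$a^2d\tau^2+Kg^\perp .$$
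On the base, $a=1$ and $g^\perp=|dz|^2$. On handle $\sigma$, the form $g^\perp$ interpolates between $|dz|^2$ near $\tau=1$ and $A_\sigma^*|dz|^2$ near $\tau=2$, and $a=1+(\ell_\sigma(z)-2)\chi(\tau)$. Here $\chi\geq0$ is smooth, is supported in $(1,2)$ and has integral $1$. The constant $K$ is chosen in the next step.

\medskip
{\bf Step 3: curves in the model.} A {\it passage} of a curve $\gamma$ in $N_P$ is a subarc which crosses a handle from one end to the other, meeting the ends only at its endpoints. It is {\it forward} if it goes from $\tau=1$ to $\tau=2$, and {\it backward} otherwise. Let $v(\gamma)$ be the sum over the passages of $\pm(P+e_\sigma)$, with the sign $+$ for forward ones. We claim that, for $K$ large,
\begin{equation}\label{model}
\len(\gamma)\geq|v(\gamma)|-2 .
\end{equation}
Choose a unit vector $c$ with $c\cdot v(\gamma)=|v(\gamma)|$. Reversing $\gamma$ and changing $c$ to $-c$ if necessary, assume $c\cdot P\geq0$. A backward passage has length at least $\Delta+2$ and contributes at most $\Delta$ to $c\cdot v$. So it contributes at least $2$ to $\len-c\cdot v$. The number of maximal strings of consecutive forward passages exceeds the number of backward passages by at most one. It therefore suffices to show that each such string contributes at least $-2$.

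Consider a string of forward passages through handles $\sigma_1,\dots,\sigma_T$. Cut the corresponding arc into $T$ pieces at the starting points of the passages. Let $j_t$ be the integral of $\sqrt{g^\perp(\dot\gamma,\dot\gamma)}$ over piece $t$. Let $z_t$ be the transversal coordinate of a point of passage $t$ at which $\kappa_{\sigma_t}$ is least.

Between passages $t$ and $t+1$ the curve stays in the base, apart from incursions into handles which return by the end they entered. Read its transversal coordinate in the base, applying $A_\sigma$ on the parts attached at $\tau=2$. This gives a path from $A_{\sigma_t}z_t$ to $z_{t+1}$ of length at most a constant times $j_t+j_{t+1}$. Since the jumps are bounded, the energy of $(\sigma_t,z_t)$ satisfies
$$E\leq C_1\sum_t\min(j_t,1)^2,$$
with $C_1$ independent of $K$.

Every piece but the last also crosses the base. So the integral of $a|\dot\tau|$ over piece $t$ is at least $\ell_t$, where $\ell_t=\ell_{\sigma_t}(z_t)$ for $t<T$ and $\ell_T=\ell_{\sigma_T}(z_T)-1$. Take $K\geq4RC_1+C_1^2$. By Minkowski's inequality, piece $t$ has length at least
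$$\sqrt{\ell_t^2+Kj_t^2}\geq\ell_t+C_1\min(j_t,1)^2 .$$
By \eqref{square} and (Q1), the string contributes at least $-1+E-\frac{C}{2R}(1+E)\geq-2$. This proves \eqref{model}.

\medskip
{\bf Step 4: embedding.} We embed the $N_P$, $P\in\cP$, disjointly in $M$ by $C^{r+1}$ maps, so that the loop running forward through the base and handle $\sigma$ has class $\Lambda(P+e_\sigma)$.

Place the bases, prolonged by collars at both ends, in disjoint balls. Along the collars, shrink each $D_\sigma$ and each $A_\sigma(D_\sigma)$ within itself to a tiny affinely parametrized box. Join the two tiny boxes by a thin tube around an arc in the required class. Since $n\geq3$, the arcs can be taken embedded and disjoint. The parametrizations at the two ends of a tube can be matched, because $A_\sigma$ preserves orientation and so does every loop with class in $2\rH_1(M;\Z)$.

Let $N$ be the union of the $N_P$, and extend its metric to a $C^r$ metric $g_1$ on $M$. Each orbit given by (Q2) traces in each $N_P$ a curve along $\partial/\partial\tau$. After discarding their first turn, all these curves lie in a compact set $\cK\subset\operatorname{int}N$. Choose an open set $U\supset\cK$ with $\overline U\subset\operatorname{int}N$. Put $g=f^2g_1$, where $f\geq1$ is smooth, equals $1$ on $\cK$, and equals a large constant $F$ outside $U$.

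\medskip
{\bf Step 5: the stable norm.} Let $\eta$ be a smooth closed $1$-form with values in $\rH_1(M;\R)$ such that $\int_\gamma\eta=[\gamma]$ for closed curves. There is $C_2$ with $\|\int_\gamma\eta\|\leq C_2\len_{g_1}(\gamma)$ for every arc. For an arc in $N_P$, the difference $\int_\gamma\eta-\Lambda v(\gamma)$ is bounded. Since $\|\Lambda v\|\leq|v|$, \eqref{model} gives
$$\len_{g_1}(\gamma)\geq\Big\|\int_\gamma\eta\Big\|-C_3\qquad\text{for every arc }\gamma\text{ in }N.$$
This proves (S1) for closed curves contained in $N$.

For any other closed curve, consider its finitely many maximal subarcs in $\operatorname{int}N$ which meet $\overline U$. Each contains an arc outside $U$ of $g_1$-length at least $\delta=\dist_{g_1}(\overline U,\partial N)$. If $(F-1)\delta\geq C_3$, each of these subarcs has $g$-length at least $\|\int\eta\|$. The rest of the curve lies outside $U$, so the same is true of it if $F\geq C_2$. Hence (S1) holds for $g$, and for every $g'\geq g$.

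Every ray contains a class $h=\Lambda v$ with $\|h\|=|v|=R$. Write $v=P+y$ with $P\in\Z^d$ and $y\in[0,1)^d$; then $P\in\cP$. Follow the orbit given by (Q2) in $N_P$ for $T$ turns, and close it up by a path of bounded length. The resulting curve has class $Th+o(T)$ and length
$$T\,\frac{R^2+|P+y|^2}{2R}+o(T)=TR+o(T).$$
This is (S2), and it holds for every metric which equals $g$ on $\cK$.
\end{proof}

\section{A finitely differentiable machine}\label{sec4}

For an integer $B\geq2$, let $\Z_B$ be the ring of $B$-adic integers $\theta=\sum_{j\geq0}\theta_jB^j$, and put
$$\vartheta(\theta)=\sum_{j\geq0}\theta_jB^{-j-1}\in[0,1].$$
The van der Corput sequence $\vartheta(0),\vartheta(1),\dots$ is equidistributed in $[0,1)$.

We use two results from \cite[Chapter VI]{Stein}. Let $X\subset\R^m$ be compact, let $l\geq1$ be an integer, and let $l<\alpha<l+1$.
\begin{itemize}
\item (Whitney extension.) A function on $X$ satisfying $|f(x)-f(x')|\leq C|x-x'|^\alpha$ extends to a $C^l$ function on $\R^m$ with bounded derivatives. The derivatives of orders $1,\dots,l$ vanish on $X$, and $|f(z)-f(x)|\leq C'|z-x|^\alpha$ for $x\in X$, $z\in\R^m$.
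\item (Regularized distance, raised to the power $\alpha$.) There is a $C^l$ function $V$ with $\dist(\cdot,X)^\alpha\leq V\leq C\dist(\cdot,X)^\alpha$.
\end{itemize}

\begin{Prop}\label{finite}
For every integer $r\geq2$ and all weights $w_1,\dots,w_d>0$, there is a quadratic $C^r$ machine of dimension $r+1$.
\end{Prop}

\begin{proof}
Put $m=r+1$, $B=q^m$ and $\lambda=1/(8q)$, where $q$ is even and so large that $B^{-1}<\lambda^\alpha$ for some $\alpha\in(r,r+1)$. The constants $C$ below do not depend on $y$.

\medskip
{\bf The machine.} Let $\psi:\R/B\Z\to[0,q-1]^m$ run at unit speed through a Hamiltonian cycle of the grid $\{0,\dots,q-1\}^m$. If $u-u'$ is an integer not divisible by $B$, then $|\psi(u)-\psi(u')|_\infty\geq\frac12$. Define
$$\iota(\theta)=\sum_{j\geq0}\lambda^j\psi(\theta/B^j),\qquad X=\iota(\Z_B).$$
The $j$-th term makes sense, as it depends only on $\theta$ modulo $B^{j+1}$.

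Suppose that $\theta$ and $\theta'$ first differ in the digit of index $J$. Then $|\iota(\theta)-\iota(\theta')|_\infty\geq\lambda^J/4$. The $j$-th term of $\iota(\theta+1)-\iota(\theta)$ has size at most $(\lambda/B)^j$. So the values of this difference at $\theta$ and $\theta'$ differ by at most $C(\lambda/B)^J\leq C\lambda^{(\alpha+1)J}$. By Whitney extension there is a Lipschitz $C^{r+1}$ map $A:\R^m\to\R^m$ with
$$A(\iota(\theta))=\iota(\theta+1),\qquad DA={\rm Id}\ \text{ on }X .$$
Likewise, the function $s(\iota(\theta))=2\dist(\vartheta(\theta),\Z)$ varies by at most $2B^{-J}$ between $\theta$ and $\theta'$. It extends to a $C^r$ function $s$ with $|s(z)-s(x)|\leq C|z-x|^\alpha$ for $x\in X$.

Cover $X$ by the interiors of finitely many cubes on which $A$ is an orientation-preserving embedding. The machine has one vertex, and one edge for each such cube $D$ and each $e\in\{0,1\}^d$. This edge carries $D$, $A|_D$, $e$ and
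$$\kappa(z)=2s(z)\sum_iw_ie^i+C_0V(z),$$
where $C_0$ is chosen below.

\medskip
{\bf Property (Q2).} Take $z_t=\iota(t)$, in a cube which contains it with a uniform margin. Take $e_t^i=1$ exactly when $s(z_t)<y^i$. The numbers $s(z_t)$ are equidistributed in $[0,1]$. So the averages converge to $y$ and to $\sum_iw_i\int_0^{y^i}2s\,ds=|y|^2$.

\medskip
{\bf Property (Q1).} Given $y\in\R^d$, let $W$ be the $1$-periodic function
$$x\mapsto-2\sum_iw_i\big(y^i-2\dist(x,\Z)\big)_+$$
minus its mean. That mean is at least $-|y|^2$. Hence, for every edge and all $z\in D$, $\theta\in\Z_B$,
\begin{equation}\label{price}
\kappa(z)-2y\cdot e+|y|^2\geq W(\vartheta(\theta))+C_0V(z)-C|z-\iota(\theta)|^\alpha .
\end{equation}

Put $S_j(x)=\sum_{i=0}^{B^j-1}W(x+iB^{-j})$. The derivative $W'$ has mean zero and total variation at most $C$. Comparing its Riemann sums with its integral gives $|S_j'|\leq C$. Since $S_j$ has mean zero and period $B^{-j}$, it follows that $|S_j|\leq CB^{-j}$. Define
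$$U(\theta)=\sum_{j\geq0}\ \sum_{0\leq a<\theta_j}S_j\Big(aB^{-j-1}+\sum_{i>j}\theta_iB^{-i-1}\Big).$$
Then $|U|\leq C$. If $\theta$ and $\theta'$ first differ at index $J$, use the bound on $S_j'$ for $j<J$ and the bound on $S_j$ for $j\geq J$. This gives
$$|U(\theta)-U(\theta')|\leq C(J+1)B^{-J}\leq C|\iota(\theta)-\iota(\theta')|^\alpha .$$
For an integer $T\geq0$, splitting $[0,T)$ into $B$-adic blocks gives $U(T)=\sum_{t<T}W(\vartheta(t))$. By density, $W(\vartheta(\theta))=U(\theta+1)-U(\theta)$ on $\Z_B$.

Now take a pseudo-orbit. Let $\iota(\theta^{(t)})$ be a point of $X$ nearest to $z_t$, at distance $\delta_t$. Then
$$|\iota(\theta^{(t+1)})-\iota(\theta^{(t)}+1)|\leq C(\delta_t+\delta_{t+1}+\e_t).$$
By \eqref{price}, the $t$-th term in (Q1) is therefore at least
$$U(\theta^{(t+1)})-U(\theta^{(t)})+C_0\delta_t^\alpha-C\big(\delta_t^\alpha+\delta_{t+1}^\alpha+\e_t^\alpha\big),$$
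with $C$ independent of $C_0$. For the last term we use \eqref{price} and $|W|\leq C$ instead. Take $C_0\geq2C$ and sum. The jumps are bounded and $\alpha>2$, so $\sum\e_t^\alpha\leq CE$, and (Q1) follows.
\end{proof}

\section{A smooth machine}\label{sec5}

In this section all the weights $w_i$ equal $1$.

\begin{Prop}\label{smooth}
For every $d\geq1$ there is a quadratic $C^\infty$ machine of dimension $15$.
\end{Prop}

Its maps will be affine, and its costs constant on each box. The construction rests on the identity
\begin{equation}\label{variance}
B\sum_{k=1}^B|n_k-B^jy|^2=\Big|\sum_{k=1}^Bn_k-B^{j+1}y\Big|^2+\sum_{k<l}|n_k-n_l|^2 .
\end{equation}
The machine charges $|e|^2$ at each step. It then groups the steps into blocks of length $B,B^2,\dots$, and for each block refunds the last sum in \eqref{variance}, suitably scaled. Each scale is handled by one disk of a Tower of Hanoi.

\subsection{The rules}

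Let $B\geq d+1$ be an integer, to be fixed below. There are three pegs, indexed by $\Z/3$, each holding a stack of labelled disks. A {\it label} consists of
\begin{itemize}
\item a direction $o\in\{\pm1\}$, a flag $f\in\{0,1\}$ and a pointer $\pi\in\Z/3$;
\item a counter $\nu\in\{0,\dots,B-1\}$ and two residues $x_0,S\in\Z/2d$;
\item a message $\mu\in\Z/2d\cup\{\emptyset\}$ and an integer balance $b\in[-B,2B)$.
\end{itemize}
The set $\cA$ of labels has at most $C_dB^2$ elements, where $C_d$ depends only on $d$. We define three operations. An operation is not allowed if one of its requirements fails.

\medskip
\noindent{\bf Exchange.} A disk receives an {\it input} $x\in\Z/2d\cup\{\emptyset\}$ and makes a {\it payment} $p$. If $x=\emptyset$, put $\rho=0$. Otherwise do the following, in order:
\begin{itemize}
\item if $\nu=0$, reset $x_0=x$ and $S=0$;
\item require $x\equiv x_0+\delta$ for some $\delta\in\{0,\dots,d\}$, and put $\rho=(2\nu+1-B)\delta$;
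\item add $x$ to $S$ and $1$ to $\nu$;
\item if now $\nu=B$, require $\mu=\emptyset$, and set $\mu=S$ and $\nu=0$.
\end{itemize}
In both cases write $b+\rho=Bp+b'$ with $0\leq b'<B$, and replace $b$ by $b'$. Note that $|p|\leq d+1$, and that $o,f,\pi$ are unchanged.

A {\it group} is a sequence of $B$ consecutive nonempty inputs, the first of which is received with $\nu=0$. Over a group,
\begin{equation}\label{refund}
\sum\rho=\sum_{k=1}^B(2k-1-B)\delta_k=\sum_{k<l}(\delta_l-\delta_k).
\end{equation}

\noindent{\bf Move.} A disk goes from its peg $u$ to the peg $u+o$.
\begin{itemize}
\item If $f=1$, the move is a {\it take-off}. The disk sets $f=0$ and $\pi=u$.
\item If $f=0$, the move is a {\it landing}. The top disk of stack $u+o$ performs an exchange whose input is the message of the moving disk. The moving disk adds the payment to its balance, which is required to stay in range. It then sets $\mu=\emptyset$ and $f=1$, and copies the pointer of the disk on which it lands.
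\end{itemize}

\noindent{\bf Round.} One disk, the {\it light} disk, has a peg and a label but is not recorded in the stacks. A round with input $x$ has three stages:
\begin{enumerate}
\item the light disk moves;
\item it performs an exchange with input $x$;
\item the top disk of the stack indicated by the light disk's pointer moves. This {\it heavy move} is required neither to start nor to end at the peg now occupied by the light disk.
\end{enumerate}

A round is specified by the initial peg and label of the light disk, the input, and the labels it reads from the stacks. So there are finitely many rounds. We view each as an edge from the initial to the final state (peg and label) of the light disk. On each stack, a round replaces a top word $\omega$ by a word $\omega'$, both of length at most $2$ and possibly empty.

Let $I=[0,1]^5$, $q=\lceil(\#\cA)^{1/5}\rceil$ and $\lambda=1/(2q+1)$. Choose homotheties $\varphi_a$ of ratio $\lambda$, for $a\in\cA$, which map $I$ onto cubes in the interior of $I$ at mutual distance at least $\lambda$ in the sup norm. Since $\lambda^{-2}=O(B^{4/5})$, we can fix $B$ so that
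\begin{equation}\label{choiceB}
6\lambda^{-2}<B .
\end{equation}
For a word $\omega=a_1\dots a_k$, read from the top, put $\varphi_\omega=\varphi_{a_1}\circ\dots\circ\varphi_{a_k}$. To a round we attach the box $\prod\varphi_\omega(I)\subset\R^{15}$ and the map $\prod\varphi_{\omega'}\circ\varphi_\omega^{-1}$, the products being over the three stacks. We write $z^u$ for the component of $z$ corresponding to stack $u$. A finite pseudo-orbit of this graph of rounds is called a {\it chain}.

The machine of Proposition \ref{smooth} has one edge for each round and each $e\in\{0,1\}^d$ such that the input of the round is $\sum_ie^i$ modulo $2d$. Its cost is
$$\kappa=|e|^2-p,$$
where $p$ is the payment in stage 2.

\subsection{The lower bound}

Fix $y\in\R^d$. The constants $C$ depend only on $d$ and $B$. For $j\geq0$ put $\Gamma_j(\emptyset)=0$ and
$$\Gamma_j(x)=\min\Big\{|n-B^jy|^2:\ n\in\Z^d,\ \sum_in^i\equiv x\bmod2d\Big\}.$$
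Then $0\leq\Gamma_j\leq C$. For a chain $\cC$, let $\Phi_j(\cC)$ be the sum of $\Gamma_j(x)-p$ over the exchanges performed by the light disk.

\begin{Lem}\label{account}
For every chain $\cC$ and every $j\geq0$,
$$B\,\Phi_j(\cC)\geq\sum\big(\Gamma_{j+1}(x')-p'\big)-C .$$
The sum is over the landings of the light disk, and $x',p'$ are the input and payment of the exchange which the landing triggers.
\end{Lem}

\begin{proof}
Let $x_1,\dots,x_B$ be a group received by the light disk, with sum $S$, and let $n_k$ realize $\Gamma_j(x_k)$. The integer $\sum_i(n_l^i-n_k^i)$ is congruent to $\delta_l-\delta_k$ modulo $2d$, and $|\delta_l-\delta_k|\leq d$. Therefore
$$|n_l-n_k|^2\geq\Big|\sum_i(n_l^i-n_k^i)\Big|\geq|\delta_l-\delta_k| .$$
By \eqref{variance} and \eqref{refund},
$$B\sum_k\Gamma_j(x_k)\geq\Gamma_{j+1}(S)+\sum\rho .$$
The nonempty inputs of $\cC$ split into groups and at most two incomplete groups. With at most two exceptions, the nonempty messages $x'$ are the sums of distinct complete groups. So, over the whole chain,
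$$B\sum\Gamma_j(x)\geq\sum\Gamma_{j+1}(x')+\sum\rho-C .$$
Finally, $\sum\rho+\sum p'-B\sum p$ is the change in the balance of the light disk, so its absolute value is at most $3B$. The lemma follows.
\end{proof}

The next lemma says that the rules are self-similar, even in the presence of jumps.

\begin{Lem}\label{derive}
Let $\cC$ be a chain of energy $E$. There is a family of at most $1+\lambda^{-2}E$ chains, called the {\rm derived chains} of $\cC$, such that
\begin{itemize}
\item their total length is at most half the length of $\cC$;
\item their total energy is at most $6\lambda^{-2}E$;
\item for every $j$, the sum of $\Phi_{j+1}$ over them is at most $B\,\Phi_j(\cC)+C(1+\lambda^{-2}E)$.
\end{itemize}
\end{Lem}

\begin{proof}
The light disk alternately takes off and lands. Consider a {\it pair} of rounds $t,t+1$, the first being a take-off from a peg $u$. Let $o$ be the direction of the light disk, and put $u_1=u+o$ and $u_2=u-o$.

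In round $t$ the light disk goes to $u_1$ and points to $u$. The heavy move thus starts at $u$ and avoids $u_1$, so it ends at $u_2$. Call the disk which makes it the {\it second disk}. In round $t+1$ the light disk lands on $u_1+o=u_2$, and the heavy move involves only the stacks $u$ and $u_1$.

Call the pair {\it matched} if the label read on top of stack $u_2$ in round $t+1$ is the label $a$ put there in round $t$. In that case the light disk copies the pointer of the second disk. Consequently the following three operations form a round, in which the second disk plays the part of the light disk:
\begin{enumerate}
\item the heavy move of round $t$;
\item the exchange triggered by the landing of the light disk in round $t+1$;
\item the heavy move of round $t+1$.
\end{enumerate}
Call it the {\it derived round}. Its box contains the point $\hat z$ defined by
$$\hat z^{u_2}=z_t^{u_2},\qquad\hat z^{u}=z_{t+1}^{u},\qquad\hat z^{u_1}=z_{t+1}^{u_1}.$$
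The image of $\hat z$ under the derived round has $u_2$-component $\varphi_a^{-1}\big((A_{\sigma_t}z_t)^{u_2}\big)$. Its other two components are those of $A_{\sigma_{t+1}}z_{t+1}$.

Round $t+2$, if there is one, is a take-off from $u_2$. Its heavy move goes from $u_2$ to $u_1$, and it leaves stack $u$ untouched. Call the pairs $(t,t+1)$ and $(t+2,t+3)$ {\it linked} if the label removed from stack $u_2$ in round $t+2$ is the one written there in round $t+1$.

Suppose that both pairs are matched and that they are linked. Then their derived rounds form a path, and the second derived point has components $z_{t+2}^{u_1}$, $z_{t+3}^{u}$ and $z_{t+3}^{u_2}$. The jump between the two derived rounds is at most
\begin{itemize}
\item $\e_{t+1}$ on stack $u_1$;
\item $\e_{t+1}+\e_{t+2}$ on stack $u$;
\item $\lambda^{-1}(\e_t+\e_{t+1})+\e_{t+2}$ on stack $u_2$, because round $t+1$ acts there by a translation and round $t+2$ removes the top label.
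\end{itemize}
Its square is thus at most $3\lambda^{-2}(\e_t^2+\e_{t+1}^2+\e_{t+2}^2)$.

The derived chains are those given by the maximal strings of matched, consecutively linked pairs. The bound on their length is clear. The bound on their energy follows because each $\e_t$ is used at most twice.

If the pair $(t,t+1)$ is not matched, then $\e_t\geq\lambda$, since distinct cubes $\varphi_a(I)$ are at least $\lambda$ apart. If it is not linked to the next pair, then $\e_{t+1}\geq\lambda$. So there are at most $\lambda^{-2}E$ such failures, which bounds the number of derived chains. Moreover, all but at most $1+\lambda^{-2}E$ landings of the light disk belong to matched pairs. The exchanges which these landings trigger are exactly the stage 2 exchanges of the derived rounds. The last assertion now follows from Lemma \ref{account}.
\end{proof}

\begin{proof}[Proof of {\rm(Q1)}]
Start from a pseudo-orbit of energy $E$, viewed as a chain, and apply Lemma \ref{derive} repeatedly. Let $N_j$ be the number of chains in generation $j$, let $E_j$ be their total energy, and let $\Phi^{(j)}$ be the sum of $\Phi_j$ over them. Then $E_{j+1}\leq6\lambda^{-2}E_j$ and $N_{j+1}\leq N_j+\lambda^{-2}E_j$. Hence
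$$\Phi^{(j)}\geq B^{-1}\Phi^{(j+1)}-C(N_j+\lambda^{-2}E_j)\geq B^{-1}\Phi^{(j+1)}-C(6\lambda^{-2})^j(1+E).$$
The generations are eventually empty. By \eqref{choiceB},
$$\Phi^{(0)}\geq-C(1+E)\sum_{j\geq0}(6\lambda^{-2}/B)^j\geq-C(1+E).$$
Since $\kappa-2y\cdot e+|y|^2=|e-y|^2-p\geq\Gamma_0(x)-p$, this proves (Q1).
\end{proof}

\subsection{The optimal orbits}

We recall the classical solution of the Tower of Hanoi \cite{Hanoi}, with disks $0,1,2,\dots$ initially stacked in this order from the top of peg $0$. Move number $\tau=2^j(2i+1)$ takes disk $j$ from its peg $u$ to $u+(-1)^j$, while all smaller disks lie on the third peg. If $i$ is even, disk $j$ leaves disk $j+1$. If $i$ is odd, it is put on disk $j+1$.

\begin{proof}[Proof of {\rm(Q2)}]
Let disk $0$ be the light disk. Give disk $j$ an initial label with $o=(-1)^j$, $f=1$, $\nu=0$, $\mu=\emptyset$ and $b=0$. Fill the other two pegs with arbitrary infinite words, which will never be read. Round $t\geq0$ will consist of the classical moves $2t+1$ and $2t+2$. Moves with $i$ even are take-offs, and moves with $i$ odd are landings.

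We first check the pointers. We claim that after move $\tau$, made by disk $j$, the pointer of that disk is the starting peg of move $\tau+2^j$. For a take-off this holds because move $\tau+2^j$ is made by disk $j+1$. For a landing, the pointer is copied from disk $j+1$, whose last move was $\tau-2^j$, and the claim follows by induction on $\tau$. The case $j=0$ shows that the heavy moves obey the rules.

Each disk alternates between moves and exchanges. Its balance lies in $[0,B)$ after an exchange, and changes by at most $d+1\leq B$ before the next one, so it stays in range. One of any two consecutive moves is a landing, so each message is sent before the next group is complete.

Given $y\in[0,1)^d$, put
$$n_{j,i}=\big\lfloor B^jy+\vartheta(i)(1,\dots,1)\big\rfloor\in\Z^d,\qquad e_t=n_{0,t}\in\{0,1\}^d,$$
where integer parts are taken coordinatewise. We have $\vartheta(Bi+k)=(k+\vartheta(i))/B$ for $0\leq k<B$. Hermite's identity $\sum_{k=0}^{B-1}\lfloor x+k/B\rfloor=\lfloor Bx\rfloor$ then gives
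$$n_{j+1,i}=\sum_{k=0}^{B-1}n_{j,Bi+k}.$$
Moreover, for $k<l<B$ the difference $n_{j,Bi+l}-n_{j,Bi+k}$ lies in $\{0,1\}^d$.

By induction on $j$, the nonempty inputs of disk $j$ are the residues of the coordinate sums of $n_{j,0},n_{j,1},\dots$, and they satisfy the requirement on $\delta$. By \eqref{refund}, the sum of $\rho$ over the group of index $i$ is exactly $\sum_{k<l}|n_{j,Bi+l}-n_{j,Bi+k}|^2$.

So all the rounds are allowed. Encode a stack $a_1a_2\dots$ by the point $\bigcap_k\varphi_{a_1\dots a_k}(I)$. This gives an orbit of the machine which stays uniformly away from the boundaries of the boxes. Since $|n_{j,i}-B^jy|\leq\sqrt d$ for all $j$ and $i$, the averages of $e_t$ converge to $y$.

Fix $T$. Let $\Psi_j$ be the sum of $|n_{j,i}-B^jy|^2-p$ over the exchanges of disk $j$ in the first $T$ rounds, the first term being omitted when the input is empty. In the computation of Lemma \ref{account}, identity \eqref{variance} now gives an equality for each complete group. Hence
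$$|B\Psi_j-\Psi_{j+1}|\leq C,$$
uniformly in $j$ and $T$. As $\Psi_j=0$ for large $j$, we get $|\Psi_0|\leq C$. That is, $\sum_{t<T}(\kappa_t-2y\cdot e_t+|y|^2)$ is bounded. So the averages of $\kappa_t$ converge to $|y|^2$. This proves (Q2), and with it Proposition \ref{smooth}.
\end{proof}

\section{Non-integrability}\label{sec6}

We now assemble the results announced in Section \ref{sec1}.

\begin{Teo}\label{main}
Let $M$ be a closed connected manifold of dimension $n$, and let $\|\cdot\|$ be a Euclidean norm on $\rH_1(M;\R)$. Assume that
\begin{itemize}
\item[{\rm(a)}] either $r=\infty$, $n\geq18$ and $\|\cdot\|$ is rational,
\item[{\rm(b)}] or $r\geq2$ is an integer and $n\geq r+4$.
\end{itemize}
Then there is a $C^r$ Riemannian metric on $M$ such that
\begin{itemize}
\item $\beta(h)=\frac12\|h\|^2$ for every $h\in\rH_1(M;\R)$;
\item the zero section is the only Lipschitz Lagrangian graph in $\rT^*M$ which is invariant under the geodesic flow.
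\end{itemize}
In particular $\beta$ is real-analytic and strictly convex, and the system is not $C^0$-integrable.
\end{Teo}

\begin{proof}
Write $\|\cdot\|$ as in Lemma \ref{quotient}. In case (a), after rescaling the norm and the metric, we may assume that all the weights equal $1$. Proposition \ref{smooth} in case (a), or Proposition \ref{finite} in case (b), provides a quadratic $C^r$ machine of dimension at most $n-3$. Let $g$ and $\cK$ be given by Proposition \ref{realization}.

We add a ``big bump'', as in \cite{Bangert88}. Take a closed ball disjoint from $\cK$. Multiply $g$ by a smooth function which is at least $1$ and equals $1$ outside the interior of the ball. Choose it so that the distance from the centre to the boundary sphere exceeds the intrinsic diameter of that sphere. The new metric $g'$ has stable norm $\|\cdot\|$, which gives the first assertion.

No complete geodesic through the centre is minimizing in the universal cover. Indeed, it would have to leave the lifted ball in both directions, and a path along the sphere between the two exit points would be shorter.

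Suppose that the graph of a closed Lipschitz $1$-form $\omega$ is invariant. Almost everywhere, its tangent space is Lagrangian and contains the Hamiltonian vector field. So the Hamiltonian is constant on the graph, that is, $|\omega|_{g'}$ is constant. If this constant were positive, the orbits on the graph would lift to gradient lines of a primitive of $\omega$ on the universal cover. These lines are minimizing, and one of them passes through the centre of the ball, which is impossible. Hence $\omega=0$.
\end{proof}

\subsection{The case of tori}

\begin{Cor}
Let $g_0$ be a flat metric on $\T^n=\R^n/\Z^n$.
\begin{itemize}
\item[{\rm(i)}] If $n\geq18$ and $g_0$ has a rational Gram matrix, there are non-flat $C^\infty$ metrics with the same stable norm and the same $\beta$-function as $g_0$.
\item[{\rm(ii)}] If $r\geq2$ and $n\geq r+4$, there are such metrics of class $C^r$ for every $g_0$.
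\end{itemize}
These metrics are not $C^0$-integrable, and their volume can be arbitrarily large.
\end{Cor}

\begin{proof}
Apply Theorem \ref{main} to the stable norm of $g_0$. A flat metric has nonzero invariant Lagrangian graphs, so the metric obtained is not flat. Enlarging the bump increases the volume at will.
\end{proof}

\begin{Rem}\label{open}
The natural complete statement would be the existence of smooth counterexamples on $\T^n$ for every $n\geq3$, and we fall short of it. We do not know whether differentiability of $\beta$ implies $C^0$-integrability for $n=3,4,5$, for $C^\infty$ Lagrangians with $6\leq n\leq17$, or for real-analytic Lagrangians in any dimension $n\geq3$. The constant $18$ is not claimed to be optimal. Nor do we claim that our metrics have the same marked length spectrum as $g_0$, which is a stronger property than equality of the stable norms.
\end{Rem}

\end{document}
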